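\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Tight contact structures on negative semidefinite plumbed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we classify up to isotopy all tight contact structures on the boundary of a negative semidefinite plumbing without $(-1)$-spheres, the affine Dynkin diagrams excepted. The graph may have cycles, bad vertices, and vertices of any valence and genus. This extends Simone's classification for a cycle with one arm. As applications, we show that an upper bound of Shah and Simone is sharp, and we disprove their conjecture on adding Giroux torsion.
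\end{abstract}

\maketitle

\section{Introduction}

A classification of tight contact structures on a plumbed 3-manifold usually has two halves. Convex surface theory gives a list of candidates, and fillings or Heegaard Floer invariants show that the candidates are tight and distinct. A toroidal irreducible manifold has infinitely many tight contact structures \cite{HKM}, and there the second half is the main difficulty. Complete classifications are known for torus bundles and circle bundles \cite{Gi1,Gi2,H2}, for Seifert manifolds over $T^2$ with one singular fiber \cite{Gh}, and for the following family.

\begin{thm}[Simone \cite{Si}]\label{simone}
Let $Y_\pm$ bound the plumbing of spheres along a cycle of sign $\pm$ and weights $-a_1,\dots,-a_n$, $n\ge2$, with an arm $-z_1,\dots,-z_m$ attached at the first vertex. Suppose $a_i,z_j\ge2$ and $a_1\ge3$. Then $Y_\pm$ has $\prod(a_i-1)\prod(z_j-1)$ minimally twisting tight contact structures, all Stein fillable. It has $z_1\prod_{j\ge2}(z_j-1)$ tight contact structures of twisting $l\pi$ for each $l\ge1$ with $(-1)^l=\pm1$, and no others.
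\end{thm}

For larger graphs only parts of the answer were known. Shah and Simone \cite{SS} constructed Stein fillable structures for graphs of valence at most three with no bad vertices, and found upper bounds for such trees with two trivalent vertices. Cavallo and Matkovi\v c \cite{CM} classified the negative-twisting structures, which include all fillable ones, on negative definite Seifert spaces over $S^2$. Universally tight structures on Seifert manifolds were studied by Massot \cite{Ma}.

Let $G$ be a connected plumbing graph with at least one edge and no loops; multiple edges are allowed. A vertex $v$ has weight $-a_v$ and genus $g_v\ge0$, and an edge $e$ has a sign $\varepsilon_e$. Let $X$ be the plumbing and $Y=\partial X$. Put
\[
b_v=a_v+2g_v-2,\qquad Q(x)=-\sum_v a_vx_v^2+2\sum_{e=vw}x_vx_w .
\]
Thus $Q$ is the intersection form with all edges taken to be positive. We call $G$ \emph{good} if $Q$ is negative semidefinite, no vertex is a $(-1)$-sphere, and $G$ is not an affine Dynkin diagram of $(-2)$-spheres. Then $a_v\ge1$ and $b_v\ge0$ for all $v$. Every graph with $a_v\ge\max(2,\text{valence of }v)$ is good, apart from cycles of $(-2)$-spheres. So is every normal crossing resolution graph of a surface singularity that has an edge and no $(-1)$-sphere.

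Let $\Sigma_v$ be the surface of genus $g_v$ with one boundary circle, or \emph{hole}, for each edge at $v$. A \emph{signed multicurve} is an embedded 1-manifold together with signs on the complementary regions that alternate across it.

\begin{definition}
A \emph{decoration} of $G$ gives each vertex $v$ one of two kinds of label:
\begin{itemize}
\item an integer $r_v\in\{-b_v,-b_v+2,\dots,b_v\}$; or
\item an isotopy class of nonempty closed signed multicurve $\Gamma_v\subset\Sigma_v$.
\end{itemize}
In the second case $v$ \emph{carries curves}, and $\sigma_{v,e}$ is the sign of the region containing the hole of $e$. We say that $v$ \emph{accepts} the sign $\eta$ at $e$ if $r_v=\eta b_v$ or $\sigma_{v,e}=\eta$.
\end{definition}

Two decorations are \emph{equivalent} if they are related by the following reversible moves.
\begin{itemize}
\item \emph{Slide.} Suppose $\Gamma_v$ has a curve parallel to the hole of $e=vw$, and $w$ accepts $\varepsilon_e\sigma_{v,e}$ at $e$. Delete this curve and add one around the hole of $e$ in $\Sigma_w$, reversing the sign next to both holes. Here the label $\eta b_v$ is identified with the empty multicurve whose only region has sign $\eta$, and likewise for $w$.
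\item \emph{Exchange.} Suppose $w$ has an integer label. Choose some edges $e=vw$ for which $v$ carries curves, and push a strand of $\Gamma_v$ across each of these holes, along disjoint arcs. Change $r_w$ so as to preserve $r_w+\sum\varepsilon_e\sigma_{v,e}$, where the sum is over the chosen edges. The move is allowed if the new label satisfies $|r_w|\le b_w$.
\end{itemize}
A decoration is \emph{obstructed} if it has a contractible curve, or if there is an edge $e=vw$ such that $v$ carries curves, $w$ does not accept $\varepsilon_e\sigma_{v,e}$ at $e$, and either $w$ carries curves or $\Gamma_v$ has a curve parallel to the hole of $e$. It is \emph{admissible} if no equivalent decoration is obstructed. In Section \ref{decomp} we associate a contact structure $\xi_D$ on $Y$ to each decoration $D$. Our main result is the following.

\begin{thm}\label{main}
Let $G$ be good.
\begin{itemize}
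\item Every tight contact structure on $Y$ is isotopic to some $\xi_D$.
\item $\xi_D$ is tight if and only if $D$ is admissible.
\item Two admissible decorations give isotopic contact structures if and only if they are equivalent.
\end{itemize}
The $\prod_v(b_v+1)$ decorations without curves give exactly the contact structures induced by Stein structures on $X$.
\end{thm}

The moves preserve the number of curves, and there are finitely many decorations with a given number of curves up to diffeomorphisms of the $\Sigma_v$. Admissibility is therefore a finite check. The following cases can be written in closed form; twisting is defined in Section \ref{explicit}.

\begin{cor}\label{cycle}
Theorem \ref{simone} also holds when $a_1=2$, provided that $Q$ is negative semidefinite.
\end{cor}

\begin{cor}\label{Hshape}
Let $G$ be a chain of spheres $-a_1,\dots,-a_n$, $n\ge2$, with two arms of spheres at each end, of weights $-z^i_1,-z^i_2,\dots$ for $1\le i\le4$. Suppose all weights are at most $-2$ and $a_1,a_n\ge3$. Then $Y$ has exactly $\prod(a_i-1)\prod_{i,j}(z^i_j-1)$ tight contact structures of twisting zero along the chain, and exactly $2\prod_i\prod_{j\ge2}(z^i_j-1)$ of twisting $l\pi$ for each $l\ge1$.
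\end{cor}

These numbers are the upper bounds of \cite{SS}, where their sharpness was left open.

\begin{cor}\label{seifert}
Let $G$ be good and star-shaped, with central surface $S$ of any genus. Let the $i$-th arm consist of spheres $-z^i_1,-z^i_2,\dots$ and be attached at $p_i\in S$. The tight contact structures not induced by Stein structures on $X$ correspond bijectively to the following data:
\begin{itemize}
\item integers $\rho_i\in\{1-z^i_1,3-z^i_1,\dots,z^i_1-1\}$, and integer labels on all arm vertices after the first;
\item an isotopy class of nonempty closed signed multicurve in $S\setminus P$, where $P$ is the set of $p_i$ with $|\rho_i|=z^i_1-1$, such that each $p_i\in P$ lies in a region with the sign of $\rho_i$, and no curve bounds a disk in $S$ containing fewer than two points of $P$.
\end{itemize}
\end{cor}

Shah and Simone \cite{SS} conjectured that adding Giroux torsion along a convex incompressible torus $T$ preserves tightness whenever every $T^2\times I$ neighborhood of $T$ with convex boundary is universally tight.

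\begin{thm}\label{counter}
This conjecture is false. There is a Stein fillable counterexample whose graph consists of spheres, has valence at most three, and has no bad vertices.
\end{thm}

\begin{remark}
Semidefiniteness cannot be dropped from Theorem \ref{main}. The manifold $-\Sigma(2,3,13)$ has an indefinite graph with weights at most $-2$ and just two admissible decorations, but it has three tight contact structures \cite{To}. We do not treat graphs with $(-1)$-spheres, and we do not decide which of the structures with curves are fillable.
\end{remark}

The proof is a state traversal in the sense of Colin \cite{Co} and Honda \cite{H4}. Special cases of the exchange move appear in \cite{Gh,Si}, and the rigidity condition of \cite{SS} is a special case of the obstruction. The new point is that the traversal never needs tori other than those with two dividing curves and one of four slopes (Proposition \ref{special}). Section \ref{cst} lists the results that we quote, and Section \ref{tori} proves a connectivity lemma in $T^2\times I$. Theorem \ref{main} is proved in Section \ref{proofsec}, and its applications in Section \ref{explicit}. Three elementary lemmas are left to the Appendix.

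\section{Results from convex surface theory}\label{cst}

Contact structures are positive and co-oriented. We use Legendrian realization, flexibility, edge rounding and the Imbalance Principle as in \cite{H1}. If a convex torus or annulus has a contractible dividing curve, then there are overtwisted disks arbitrarily near it on both sides. In a tight manifold, a bypass changes the slope of a convex torus only if the torus has two dividing curves, and it then sweeps out a basic slice \cite{H1}.

A torus is \emph{minimal} if it is convex with two essential dividing curves. A \emph{layer} is a contact $T^2\times I$ with convex boundary $\partial_0\sqcup\partial_1$. We choose coordinates in which slopes increase, possibly through $\infty$, from $\partial_0$ to $\partial_1$. The \emph{twisting} of a tight layer is the total angle that they sweep out. A layer is \emph{linear} if it is obtained from $\ker(\cos t\,dx-\sin t\,dy)$, on an interval of values of $t$, by perturbing the boundary tori to be minimal.

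\begin{thm}[\cite{Gi1,H1,H3}]\label{layers}
Let $W$ be a tight layer with boundary slopes $s_0,s_1$.
\begin{enumerate}
\item If the twisting is zero and one boundary torus is minimal, then $W$ embeds in an invariant neighborhood of that torus. If both are minimal, $W$ is such a neighborhood.
\item If the twisting is positive, each rational slope swept out, including $s_0$ and $s_1$, is realized by a minimal torus. So $W$ consists of a layer with minimal boundary and two outer layers of twisting zero.
\item Suppose the boundary is minimal and the twisting lies in $(0,\pi)$. Then $W$ factors into basic slices along the shortest increasing Farey path $P$ from $s_0$ to $s_1$. Each basic slice is linear, and every choice of their co-orientations is tight. Two factorizations differ by shuffles and by contactomorphisms isotopic to the identity rel boundary.
\item If the boundary is minimal and the twisting is at least $\pi$, then $W$ is linear.
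\item A linear layer of positive twisting is determined rel boundary by its twisting and co-orientation. A minimal torus divides it into linear layers with matching co-orientations.
\end{enumerate}
\end{thm}

A shuffle replaces a single torus of the factorization, whose slope is interior to a continued fraction block. This means that its primitive vector is the average of those of its two neighbors in $P$. We call the other interior vertices of $P$ \emph{corners}. By (3)--(5), two basic slices whose co-orientations do not match have an overtwisted union if the outer slopes are equal or Farey neighbors. By (5), a Dehn twist along a torus next to a basic slice does not change the isotopy class of a contact structure.

\begin{thm}[Isotopy discretization \cite{Co,H4}]\label{discrete}
In any contact 3-manifold, two convex surfaces that are isotopic relative to their Legendrian boundary are related by finitely many contact isotopies and bypass attachments. Attaching a trivial bypass gives a contact isotopic surface.
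\end{thm}

An $S^1$-invariant contact form $u\,d\theta+\lambda$ on $\Sigma\times S^1$ determines the signed multicurve $\{u=0\}$.

\begin{thm}[\cite{Gi2}, {\cite[Section 4]{H2}}]\label{invariant}
Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. Consider contact structures on $\Sigma\times S^1$ with convex boundary whose dividing curves are fibers. Every tight one is isotopic to an invariant one. An invariant one is tight if and only if its multicurve has no contractible closed component, and it then determines the signed multicurve up to isotopy.
\end{thm}

\section{Convex tori in $T^2\times I$}\label{tori}

A \emph{family} in a contact manifold is a set of framed Legendrian links, or of unions of convex tori, in one smooth isotopy class. A member is \emph{loose} if its complement is overtwisted. Two members are \emph{parallel} if they differ in one component, and the two versions of that component cobound a product missing the other components. For knots, this annulus must induce the given framings.

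Consider the equivalence relation generated by parallelism, by contactomorphisms smoothly isotopic to the identity rel boundary, and by declaring all loose members equivalent. We say that equivalent members are \emph{joined}. A family is \emph{connected} if it has exactly one class and, when the manifold is overtwisted, has a loose member. Thus an invariant of joined members of a connected family can both prove tightness and distinguish contact structures.

\begin{lem}\label{T}
Let $W$ be a layer, not necessarily tight, whose boundary has essential dividing curves of slopes $s_0\ne s_1$. Let $P$ be the shortest increasing Farey path from $s_0$ to $s_1$. Each of the following families of boundary-parallel tori is connected:
\begin{enumerate}
\item[(a)] the minimal tori with slope in a set $\cS$ containing two vertices or a corner of $P$;
\item[(b)] the convex tori of slope $s_0$ with at most four dividing curves, and likewise for $s_1$.
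\end{enumerate}
\end{lem}

\begin{proof}
In (a), fix a vertex $s^*\in\cS$ of $P$. In (b), we may take the slope to be $s^*=s_0$. If a member $T$ is not loose, its two sides are tight. It is then parallel to a minimal torus $T^*$ at the first occurrence of the slope $s^*$.

Suppose $W$ is overtwisted. There is a loose member by Eliashberg's classification \cite{El}. Suppose that some $T$ is not joined to a loose member; we may assume $T=T^*$. If the twistings of its sides add up to less than $\pi$, the sides factor along the two parts of $P$, so $W$ is tight by Theorem \ref{layers}. Otherwise take a minimal torus $T'$ at the last occurrence of $s^*$. It is not loose either. The layers from $\partial_0$ to $T'$ and from $T$ to $\partial_1$ have twisting at least $\pi$, so they are linear apart from outer layers. They overlap, so their co-orientations match and $W$ is again tight. Both cases are contradictions.

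Now let $W$ be tight. We induct on the number of dividing curves on $\partial W$. For (a), suppose first that $\partial W$ is minimal. If the twisting exceeds $\pi$, then $T^*$ is unique up to contactomorphism. If not, every member is disjoint from a factorization along $P$, and every shuffle leaves some torus with slope in $\cS$ in place. So all members are joined. For (b), if $\partial_0$ has at most four dividing curves, a copy of it is parallel to any two given members.

By symmetry we may now assume that $\partial_0$ has at least four dividing curves in (a), and at least six in (b). Choose a ruling slope so close to $s_1$ that a ruling meets $\Gamma_{\partial_0}$ more often than $\Gamma_{\partial_1}$. Every convex annulus between rulings on $\partial_0$ and $\partial_1$ then contains a bypass for $\partial_0$. Such a bypass removes two dividing curves. By Theorem \ref{discrete} applied to these annuli, any two bypasses along rulings of $\partial_0$ are connected by a sequence in which consecutive ones are disjoint or contact isotopic.

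Every member misses some such bypass, by the Imbalance Principle in an outer layer between it and $\partial_0$. The members missing a given bypass are joined, by induction. It remains to find a member missing two disjoint bypasses. Attach both. If the slope is still $s_0$, as it must be in (b), the rest of $W$ contains a member. Otherwise the new boundary is minimal and has moved across one basic slice. If $W$ has twisting greater than $\pi$, the last occurrence of $s^*$ remains. If not, the new slope has not passed the second vertex of $P$, and $\cS$ contains a vertex other than $s_0$. In both cases a member remains.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofsec}

\subsection{Decomposing $Y$}\label{decomp}
The manifold $Y$ is a union of pieces $M_v\cong\Sigma_v\times S^1$, with oriented fibers $f_v$, glued along tori $T_e$. For $e=vw$, the class $xf_v+y\varepsilon_ef_w$ on $T_e$ has \emph{slope} $x/y$ as seen from $v$, and $y/x$ as seen from $w$. Slopes seen from $v$ increase towards the outside of $M_v$, and the boundary slopes of a section of $M_v$ add up to $-a_v$. The twisting of a Legendrian fiber is measured against the fibration framing. If the dividing set of a torus is $2(xf_v+y\varepsilon_ef_w)$, the best Legendrian copies of $f_v$ and $f_w$ on it have twisting $-|y|$ and $-|x|$.

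Take a standard neighborhood of a Legendrian fiber of twisting $-N<0$, ruled by fibers. Attach $1-\chi(\Sigma_v)$ disjoint convex vertical annuli along rulings, so that a thickening of the union is isotopic to $M_v$. After rounding edges, we call this thickening a \emph{core}. Each of its boundary tori contains a fiber of twisting $-N$. The core is \emph{horizontal} if every dividing curve on the annuli runs from one boundary component to the other. In that case its boundary slopes are $k_e/N$ with $k_e\in\mathbb Z$, and
\begin{equation}\label{round}
\sum_e k_e=\chi(\Sigma_v)-a_vN .
\end{equation}
Indeed, relative to a section the standard neighborhood has slope $1/N$, and by edge rounding each annulus lowers the sum of the slopes by $1/N$.

We write $[s,s']^\eta$ for a basic slice from slope $s$ to slope $s'$, with $\infty$ not strictly between them, where $\eta$ is the sign of the linear contact form on $f_v$. Seen from $w$, its sign is $\varepsilon_e\eta$ if its interior slopes are negative, and $-\varepsilon_e\eta$ if they are positive. The form changes sign on $f_v$ at slope $\infty$, so the following unions are overtwisted:
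\begin{equation}\label{OT}
[\infty,s]^{-\eta}\cup[s,s+1]^\eta,\qquad [s-1,s]^{-\eta}\cup[s,\infty]^\eta,\qquad [s,\infty]^\eta\cup[\infty,s]^\eta .
\end{equation}

Consider contact structures on $M_v$ with minimal boundary tori of slopes $s_e\in\mathbb Z_{\ge-1}\cup\{\infty\}$, up to isotopy through structures with convex boundary. If all slopes are finite, put $b=b_v+\sum(s_e+1)$.

Let $\Gamma\subset\Sigma_v$ be a nonempty signed multicurve with two endpoints on each hole of slope $\infty$ and none on the others. Fix a function $u$ defining $\Gamma$, constant on the holes of finite slope. Choose a contact form $u\,d\theta+\lambda$ whose characteristic foliation over each such hole has slope $s_e$, and perturb these boundary tori to be minimal. As in Lutz's theorem \cite{Lu}, $\lambda$ exists because every region abuts $\Gamma$, and the conditions on $\lambda$ are convex. So the result $\xi_\Gamma$ depends only on $\Gamma$ and the slopes.

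The next proposition is a bounded version of the classification on circle bundles \cite{Gi2,H2}.

\begin{prop}\label{local}
The tight structures on $M_v$ with the given slopes are the following, and they are pairwise distinct:
\begin{itemize}
\item $\xi_\Gamma$, where $\Gamma$ has no contractible closed curve;
\item if all slopes are finite, a structure $\zeta_r$ with no fiber of twisting zero, for each $r\in\{-b,-b+2,\dots,b\}$.
\end{itemize}
If $\Gamma$ has a contractible closed curve, $\xi_\Gamma$ is overtwisted. Basic slices attach at a hole as follows.
\begin{enumerate}
\item[(R1)] $\zeta_r\cup[s,s+1]^\eta=\zeta_{r+\eta}$.
\item[(R2)] $\xi_\Gamma\cup[s,s+1]^\eta$ is $\xi_\Gamma$ if the hole has sign $\eta$, and is overtwisted otherwise.
\item[(R3)] Attaching $[s,\infty]^\eta$ to $\zeta_{\eta b}$, or to $\xi_\Gamma$ at a hole of sign $\eta$, adds to the multicurve (empty in the first case) an arc cutting off a half-disk of sign $-\eta$. In all other cases the result is overtwisted.
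\item[(R4)] Attaching $[\infty,s]^\eta$ to $\xi_\Gamma$ connects the two endpoints so that the hole gets the sign $\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
These basic slices are themselves invariant. The multicurve is empty for $[s,s+1]$, and is one arc for the other two types. This gives the equalities in (R2)--(R4) that involve only the $\xi_\Gamma$. Reading (R4) backwards, an arc from a hole of sign $\eta$ to $\Gamma$ gives a collar $[\infty,s]^\eta$ in $\xi_\Gamma$. With \eqref{OT}, this proves the overtwistedness claims for $\xi_\Gamma$ in (R2) and (R3). Attaching a slice $[s,\infty]$ of the correct sign at each hole of finite slope reduces tightness and distinctness of the listed $\xi_\Gamma$ to Theorem \ref{invariant}.

Suppose a tight structure has a fiber of twisting zero. Boundary-parallel convex tori through copies of it have slope $\infty$, so there are disjoint collars $[\infty,s_e]$ at the holes of finite slope. By Theorem \ref{invariant} and (R4), the structure is some $\xi_\Gamma$.

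Suppose there is no such fiber, and fix a hole $e$. Take a fiber of twisting $-1$, connect it to each of the other boundary tori by a vertical annulus, and add $2g_v$ more annuli so that the complement is a collar of $T_e$. Each annulus has two dividing arcs running across it. As in \eqref{round}, the collar runs from slope $s_e-b$ to $s_e$. It avoids $\infty$, so it is a block of $b$ basic slices. Let $r$ be the sum of their signs. The rest of $M_v$ is ruled by Legendrian fibers, so up to a universal sign $r$ is the relative Euler class evaluated on a section. In particular it does not depend on the choices.

Two structures with the same $r$ differ only in the holonomy of the annuli. Hence they differ by fiberwise Dehn twists along vertical tori over boundary-parallel and nonseparating curves. The former do not change the class. The latter occur only if $g_v\ge1$, and then $b\ge1$. Make such a torus minimal by passing it through a fiber of twisting $-1$, and cut along it. The preceding paragraph gives a basic slice next to it, which absorbs the twist. So there is at most one structure for each $r$.

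The disk bundle of genus $g_v$ and Euler number $2g_v-2-b$ has $b+1$ Stein structures with distinct Chern classes \cite{Go}, and these induce distinct contact structures \cite{LM1}. A fiber bounds a disk in the filling, so its twisting is negative by the slice-Bennequin inequality \cite{LM2}. Removing standard neighborhoods of fibers of twisting $-1$ gives $b+1$ distinct structures on $M_v$. So every $r$ occurs. Shuffling in the collar now gives (R1), and with \eqref{OT} it gives the overtwistedness claim for $\zeta_r$ in (R3).

Let $\Gamma$ be a single arc cutting off a half-disk of sign $-\eta$. For large integers $s'$, the structure $\xi_\Gamma$ has an invariant collar $[s',\infty]^\eta$ containing the arc. By the parts of (R3) already proved, the complement must be $\zeta_{\eta b'}$, where $b'=b+s'-s$. By (R1), this is $\zeta_{\eta b}$ with $s'-s$ slices of sign $\eta$ attached. Together with the collar these form $[s,\infty]^\eta$, which completes (R3).

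Finally, let $c$ be an innermost contractible curve of $\Gamma$. If $\Gamma\ne c$, remove collars $[\infty,s_e]$ along arcs that avoid $c$; what remains is overtwisted by Theorem \ref{invariant}. If $\Gamma=c$, then by (R3) and (R4) the structure contains the third union in \eqref{OT}.
\end{proof}

Given a decoration $D$, put $\zeta_{r_v}$ or $\xi_{\Gamma_v}$ on each $M_v$, with all slopes equal to $-1$. Let $\xi_D$ be the result of gluing.

\begin{lem}\label{moves}
The isotopy class of $\xi_D$ is well defined and is unchanged by slides and exchanges. If $D$ is obstructed, then $\xi_D$ is overtwisted.
\end{lem}

\begin{proof}
Different gluings differ by Dehn twists along the $T_e$. A twist in the direction of the dividing curves has no effect, and modulo these the twists along $T_e$ are generated by the one in either fiber direction. All of them have no effect if there is a basic slice next to $T_e$. This is so unless both ends of $e$ are $(-2)$-spheres with integer labels. Such vertices span a forest, because $G$ is good. Rotating the fibers of $M_v$ shows that the product of the fiberwise twists along its boundary tori is isotopic to the identity. Working inwards from the leaves of the forest, we see that no twist has any effect.

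By (R3) and (R4), a curve parallel to a hole of sign $\eta$ amounts to a collar $[-1,\infty]^{-\eta}\cup[\infty,-1]^\eta$. Seen from $w$, this linear layer is $[-1,\infty]^{\eta'}\cup[\infty,-1]^{-\eta'}$ with $\eta'=\varepsilon_e\eta$. Transferring it to $M_w$ performs the slide if $w$ accepts $\eta'$, and makes $M_w$ overtwisted otherwise.

For an exchange, remove collars $[\infty,-1]$ from the neighbors of $w$ along the chosen arcs. Seen from $w$, they are slices $[-1,0]$ of signs $\varepsilon_e\sigma_{v,e}$. By (R1), we may attach them to $M_w$ and then remove slices of the opposite signs. Returning these to the neighbors performs the exchange, by (R4). If instead $w$ carries curves and does not accept $\varepsilon_e\sigma_{v,e}$, the same transfer makes $M_w$ overtwisted by (R2). Contractible curves are covered by Proposition \ref{local}.
\end{proof}

\subsection{Legendrian fibers}
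Fix any contact structure $\xi$ on $Y$, tight or not. A \emph{fiber link} is a framed, oriented Legendrian link $L=\bigsqcup L_v$, smoothly isotopic to the union of one fiber from each $M_v$, whose twistings $-n_v$ are negative. Its \emph{height} is $\sum(n_v-1)$. Let $\cL_h$ be the family of fiber links of height at most $h$.

A \emph{reduction} of $L$ at $v$ is a parallel fiber link of smaller height, obtained by replacing $L_v$. We also use this word for the new component. A \emph{skeleton} for $L$ is a choice of disjoint cores $K_v$ around the $L_v$, with the annuli in a fixed smooth isotopy class. Its complement consists of one layer $W_e$ for each edge. A reduction at $v$ is \emph{visible} if it lies in a layer next to $K_v$ and is isotopic there to $f_v$.

\begin{lem}\label{visible}
Let $L$ have height $h>0$. Every skeleton has visible reductions, and they are all joined in $\cL_{h-1}$. If some layer is overtwisted, they are joined to a loose link.
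\end{lem}

\begin{proof}
Suppose a core with $n_v\ge2$ is not horizontal. If one of its annuli has a contractible dividing curve, then visible reductions exist and all are loose. Otherwise one of its annuli has a boundary-parallel arc, and so carries a fiber of twisting greater than $-n_v$. Stabilize it if its twisting is zero, as we will do from now on without mention. This reduction can be pushed into a layer. It is parallel to every visible reduction at $v$, and it can be made at the same time as any visible reduction at another vertex. It is loose if a layer is overtwisted. So the lemma holds in this case.

Assume that all cores with $n_v\ge2$ are horizontal, with boundary slopes $k_{v,e}/n_v$. For $e=vw$ put $\delta_{v,e}=-n_w-k_{v,e}$. Let $x_v=n_v-1$. By \eqref{round},
\begin{equation}\label{count}
\sum_{v:\,x_v>0}x_v\sum_e\delta_{v,e}=-Q(x)+\sum_vb_vx_v\ \ge\ 2 .
\end{equation}
To see the inequality, note that the middle expression is even, since $a_v\equiv b_v$ mod 2, and that both of its terms are nonnegative. If both vanished, $x$ would lie in the kernel of $Q$. It would then have full support, since $G$ is connected. Hence all $b_v$ would vanish and $G$ would be an affine Dynkin diagram.

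We need the following observation.
\begin{itemize}
\item[$(*)$] Let $\delta_{v,e}\ge1$, and let $T\subset W_e$ be a boundary-parallel convex torus containing a copy of $f_w$ of twisting at least $-n_w$. Then there is a reduction at $v$ between $K_v$ and $T$.
\end{itemize}
This is clear if that region is overtwisted, or if $\Gamma_T$ meets $f_v$ fewer than $2n_v$ times. Otherwise the slope of $T$ is finite and at least $-n_w/n_v$. The region then sweeps out
\begin{equation}\label{interval}
\big[\,k_{v,e}/n_v,\ (k_{v,e}+\delta_{v,e})/n_v\,\big].
\end{equation}
By Lemma \ref{farey}, this interval meets the set $\cS$ of finite slopes with denominator less than $n_v$. A ruling on a minimal torus of such a slope is a reduction.

By \eqref{count} and $(*)$, applied to the far boundary of $W_e$, visible reductions exist. Two reductions in different layers are joined: they are parallel if they are at the same vertex, and they can be made together otherwise. If a layer is overtwisted, reductions in the other layers are loose. So we are done unless all visible reductions lie in one layer $W_e$, with $e=vw$.

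In that case all terms of \eqref{count} from other edges are nonpositive. After interchanging $v$ and $w$ if necessary, $\delta_{v,e}\ge1$ and one of the following holds:
\[
\text{(i) } n_v\ge3;\qquad \text{(ii) } n_v=2,\ \delta_{v,e}\ge2;\qquad \text{(iii) } n_v=n_w=2,\ \delta_{v,e}=\delta_{w,e}=1 .
\]
A visible reduction at $w$ lies on a convex torus. By $(*)$ it can be made together with one at $v$. So it suffices to show that the reductions at $v$ form a connected family in $W_e$. This is clear if $\partial W_e$ has a contractible dividing curve. It is also clear if the far boundary carries a reduction at $v$, since that one is parallel to all the others. So assume that the boundary slopes $s_0<s_1$ are finite and that $[s_0,s_1]$ contains \eqref{interval}.

In case (ii), $[s_0,s_1]$ contains two integers or has one in its interior. In case (iii) it is $[-3/2,-2/3]$, which has $-1$ in its interior. So in all three cases Lemma \ref{farey} shows that either $\cS$ satisfies the hypothesis of Lemma \ref{T}(a), or some $s_i$ has denominator less than $n_v/2$. Part (a) or (b) of Lemma \ref{T}, respectively, gives a connected family of tori whose rulings in the class $f_v$ are reductions. Rulings on parallel tori are parallel, and rulings on loose tori are loose. Finally, any reduction at $v$ lies on a convex torus. Either it is loose, or this torus is disjoint from a member of that family. This completes the proof.
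\end{proof}

\begin{remark}\label{enlarge}
For a vertex with $n_w=1$, the proof uses only that each boundary torus of $K_w$ is convex and contains a fiber of twisting $-1$. We may therefore enlarge $K_w$ in either of two ways. It may absorb a bypass attached to one of its annuli. It may also absorb a fiber of twisting $-1$ parallel to $L_w$, by moving a boundary torus just past a convex torus through that fiber.
\end{remark}

\begin{prop}\label{links}
The family $\cL_0$ is connected.
\end{prop}

\begin{proof}
Let $L$ have height $h>0$. We first claim that all reductions of $L$ are joined in $\cL_{h-1}$, and are joined to a loose link if $L$ is loose. Every reduction is visible for some skeleton: slide it along its annulus until it is next to $L_v$, and drag a skeleton back. If $L$ is loose, some skeleton has an overtwisted layer. By Theorem \ref{discrete} and Lemma \ref{visible}, it is enough to compare two skeleta that differ by a bypass on an annulus of some $K_v$.

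If $n_v=1$, they share a visible reduction by Remark \ref{enlarge}. If $n_v\ge2$ and one of the two annuli is not horizontal, they share the reduction found next to it. If both are horizontal, they have $2n_v\ge4$ dividing arcs. A bypass meeting three distinct arcs would create a boundary-parallel arc, so this bypass is trivial and the skeleta are contact isotopic. The claim follows.

Assign to each link of height $h$ the class of its reductions in $\cL_{h-1}$, and to each link of smaller height its own class. We check that parallel links $L,L'\in\cL_h$ get the same class. This is clear unless both have height $h$. Suppose they do, and that they differ at $w$. If $n_w=1$, Remark \ref{enlarge} gives one knot that reduces both, and the reduced links are parallel. If $n_w\ge2$, make the annulus between $L_w$ and $L'_w$ convex. If all its dividing curves run across, the links are Legendrian isotopic. Otherwise they have a common reduction or are both loose.

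Hence links of $\cL_{h-1}$ that are joined in $\cL_h$, to each other or to a loose link, are so joined in $\cL_{h-1}$. A smooth isotopy between Legendrian links can be approximated by a Legendrian isotopy after enough stabilizations \cite{FT,DG}, and a stabilization is Legendrian isotopic to a parallel link. So $\bigcup_h\cL_h$ is connected. Downward induction on $h$ finishes the proof.
\end{proof}

\subsection{The upper bound}
A \emph{system} is the image of $\bigsqcup T_e$, together with the classes $f_v$ on it, under a diffeomorphism isotopic to the identity. We keep the names $T_e$ and $M_v$ for its tori and pieces. A torus is \emph{special} if it is minimal with slope in $\{-1,0,1,\infty\}$. This condition is the same from both sides. A system is \emph{special} if all its tori are, and \emph{standard} if moreover all slopes are $-1$.

\begin{prop}\label{special}
For every contact structure on $Y$, the family of special systems is connected.
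\end{prop}

\begin{proof}
Take a skeleton of a link $L\in\cL_0$. We claim that the special tori in each layer $W_e$ form a connected family. This is clear if a boundary torus is special or has a contractible dividing curve. Otherwise we use that the boundary tori contain copies of $f_v$ and $f_w$, respectively, of twisting $-1$. Their slopes satisfy
\[
s_0\in\{\infty,\pm2,\pm3,\dots\},\qquad s_1\in\{0,\pm\tfrac12,\pm\tfrac13,\dots\},
\]
and the claim follows from Lemmas \ref{four} and \ref{T}(a).

So the special systems lying in the layers of one skeleton are joined, and are joined to a loose system if a layer is overtwisted. Two skeleta that differ by a bypass share such a system, as we see by enlarging a core as in Remark \ref{enlarge}. By Lemma \ref{topology}(1), any special system in which each $L_v$ is a fiber of $M_v$ lies in the layers of some skeleton of $L$. Theorem \ref{discrete} now shows that $L$ determines one class of special systems, which is the loose class if $L$ is loose. Parallel links determine the same class, by the second enlargement in Remark \ref{enlarge}. Every special system arises in this way, since each piece has a fiber of twisting $-1$ near its boundary. Now apply Proposition \ref{links}.
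\end{proof}

Let $\cT$ be a special system that is not loose. By (R1) and (R2), each piece has disjoint collars $[-1,0]$ or $[-1,0]\cup[0,1]$ at its holes of slope $0$ or $1$. We call a choice of all these collars a \emph{trimming}. An edge of slope $0$ or $\infty$ gets a collar on one side, and an edge of slope $1$ gets one on each side. Replacing each such $T_e$ by the inner boundary of one of its collars gives a standard system, which we call a \emph{normalization} of $\cT$.

If $\xi$ is tight, it therefore has a standard system, and Proposition \ref{local} shows that $\xi$ is isotopic to some $\xi_D$. By Lemma \ref{moves}, $D$ is admissible and only its equivalence class matters. This is the upper bound.

\subsection{The lower bound}
Let $\xi$ again be arbitrary. A standard system that is not loose has a decoration, which is well defined by Proposition \ref{local} and Lemma \ref{topology}(2). Let $\Phi$ of the system be the equivalence class of this decoration if it is admissible. Set $\Phi=0$ for all other standard systems, and for all loose special systems.

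\begin{lem}\label{normal}
If $\cT$ is special and not loose, then $\Phi$ takes the same value on all normalizations of $\cT$.
\end{lem}

\begin{proof}
Suppose $\Phi\ne0$ for one normalization. Changing the side chosen at an edge of slope $1$ transfers a layer of twisting $\pi$ from one piece to the other. By (R1)--(R4), this layer accounts for a curve parallel to the hole in the first piece. The decoration is not obstructed, so the transfer is a slide. Thus $\Phi$ does not depend on the sides.

Next we change the trimming in one piece $M_v$. By (R1)--(R4), only the signs of the slices matter. If $M_v=\xi_\Gamma$, these signs are determined by (R2). Let $M_v=\zeta_r$. A neighbor across a hole of slope $0$ has a boundary torus of slope $\infty$, so it carries curves. If $M_v$ has no hole of slope $1$, then (R1) and (R4) show that two choices of signs differ by an exchange.

Suppose $M_v$ has a hole of slope $1$. At all such holes, choose the collar on the far side. In the normalization $v$ then carries curves. By (R3), all slices of $\zeta_r$ outside the collars at holes of slope $0$ have a common sign $\eta$, and the holes of slope $0$ get the sign $\eta$. The neighbors at these holes carry curves and the decoration is not obstructed, so those collars have sign $\eta$ too. Hence $r=\eta b$, and there is only one choice of signs.
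\end{proof}

Define $\Phi(\cT)$ to be this common value.

\begin{lem}\label{parallel}
Parallel special systems $\cT$ and $\cT'$ have the same value of $\Phi$.
\end{lem}

\begin{proof}
We may assume $\Phi(\cT)\ne0$, so the layer between them is tight. If its twisting is zero, they are contact isotopic. Otherwise we subdivide it at the special slopes. It suffices to treat the transfer of one basic slice $B$ from $M_w$ to $M_v$ along $e=vw$. Seen from $v$, it is one of $[-1,0]$, $[0,1]$, $[1,\infty]$, $[\infty,-1]$; let $\eta$ be its sign.

Choose collars as in a trimming for $M_v$, for $M_w\setminus B$, and for the other pieces. At $e$, use the standard torus on the side of $v$ in the first two cases, and on the side of $w$ in the last two. The resulting standard system is a normalization of $\cT$. It is also one of $\cT'$, provided $M_v\cup B$ is tight. By Proposition \ref{local}, tightness could fail only in the following ways.
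\begin{itemize}
\item $B=[-1,0]^\eta$, and $M_v=\xi_\Gamma$ has sign $-\eta$ at the hole. Since $M_w$ contains $B$, it carries curves and its hole has sign $\varepsilon_e\eta$. The normalization is obstructed.
\item $B=[0,1]^\eta$, and $M_v=\xi_\Gamma$ has sign $-\eta$ at the hole. The normalized piece at $w$ then has the collar $[1,\infty]^{\eta'}\cup[\infty,-1]^{\eta'}$, with $\eta'=-\varepsilon_e\eta$. By (R3) and (R4) it has a contractible curve.
\item $B$ is $[1,\infty]^\eta$ and violates (R3), or is $[\infty,-1]^\eta$ and creates a contractible curve. The normalization attaches $B$ to $M_v$ with only its other collars removed. Removing them does not change $\Gamma$. If $M_v=\zeta_r$ has a slice of sign $-\eta$, we can choose to leave that slice at $e$. The normalization is then loose.
\end{itemize}
Each case contradicts $\Phi(\cT)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
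By Lemma \ref{parallel} and Proposition \ref{special}, $\Phi$ is constant on the special systems of $(Y,\xi)$, and it is zero if $\xi$ is overtwisted. If $D$ is admissible, the defining system of $\xi_D$ has $\Phi=[D]$. So $\xi_D$ is tight and determines $[D]$. Together with the upper bound, this proves the three listed statements.

The plumbing of the cotangent disk bundles of the surfaces according to $G$ is Stein, with one 2-handle for each vertex. Stabilizing the attaching circle at $v$ exactly $b_v$ times gives $\prod(b_v+1)$ Stein structures on $X$ with distinct Chern classes \cite{Go}. They induce distinct contact structures \cite{LM1}. Each fiber bounds a disk in $X$, so by \cite{LM2} a Stein structure on $X$ allows no fiber of twisting zero. Its decoration therefore has no curves. There are exactly $\prod(b_v+1)$ such decorations.
\end{proof}

\section{Some explicit classifications}\label{explicit}

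Following \cite{Si}, the \emph{twisting} of a tight structure along $e$ is the largest $l\pi$, $l\in\mathbb Z_{\ge0}$, that is the twisting of a layer isotopic to a neighborhood of $T_e$.

\begin{prop}\label{twisting}
Let $D$ be admissible and $e=vw$. The twisting of $\xi_D$ along $e$ is $l\pi$, where $l$ is the largest number of curves parallel to the hole of $e$ in $\Sigma_v$ among decorations equivalent to $D$.
\end{prop}

\begin{proof}
By (R3) and (R4), $l$ such curves give a layer of twisting $l\pi$. Conversely, a layer of twisting $l\pi>0$ contains a layer $W$ with special boundary, made of $4l-1$ slices between consecutive special slopes. Choose a fiber link outside $W$ with $n_v=n_w=1$. For a skeleton with $W\subset W_e$, the visible reductions miss $W$. So we can lower the height to zero, and then find special tori for the other edges, without touching $W$. Now normalize. Each boundary torus of $W$ stays put, moves outwards through a collar, or moves inwards by one slice. We obtain a layer with standard boundary and at least $4l-3$ slices, hence of twisting at least $l\pi$. Adding it to $M_v$ gives $l$ parallel curves.
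\end{proof}

In the next proofs we use the following observation. A curve in an arm, or parallel to the hole leading into an arm, can be slid outwards until the decoration is obstructed. So admissible decorations have no such curves.

\begin{proof}[Proof of Corollary \ref{seifert}]
All curves lie in the central surface, and the only moves are exchanges at the first vertices of the arms. Take the edges to be positive, as we may in a tree. Let $\rho_i$ be the label of the first vertex of the $i$-th arm plus the sign of the $i$-th hole. Exchanges preserve $\rho_i$. They allow strands to cross $p_i$ exactly when $|\rho_i|<z^i_1-1$, so they generate isotopy in $S\setminus P$. They can make a curve contractible or parallel to a hole exactly when some curve bounds a disk containing at most one point of $P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Hshape}]
Again take the edges to be positive. Every curve of an admissible decoration is parallel to a hole on the central chain, and can be slid along the whole chain. So the labels on the chain are determined, up to slides, by the number $l\ge1$ of curves and by the sign $\eta$ of the arm holes at one end. An exchange at an arm would produce a curve parallel to the hole of the neighboring arm. Hence the first vertex of each arm has the extreme label that forbids exchanges. The remaining labels are free. These decorations admit only slides along the chain, which preserve $\eta$ and meet no obstruction. The count follows from Theorem \ref{main} and Proposition \ref{twisting}.
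\end{proof}

In \cite{SS}, twisting is measured with unperturbed linear layers. This gives the same number here, since $a_1\ge3$ lets us extend our layers by a basic slice.

\begin{proof}[Proof of Corollary \ref{cycle}]
The graph is good, and some $a_i$ is at least $3$. Each curve of an admissible decoration can be slid around the cycle, from one side of the trivalent vertex to the other. Collect all $l\ge1$ curves around a fixed hole of that vertex. The slides meet no obstruction exactly when $(-1)^l$ is the sign of the cycle and the other labels on the cycle are the extreme ones dictated by the sign $\eta$ of the arm hole. The remaining data are $\eta$ and the labels on the arm.

The only exchanges are at the first vertex of the arm. If its label is $r$ and its edge to the cycle is taken to be positive, they identify the pairs $(\eta,r)$ with the same sum, and they create no obstruction. There are $z_1$ possible sums. Proposition \ref{twisting} shows that the twisting is $l\pi$.
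\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Take four $(-3)$-spheres $x,v,w,y$, with an edge $xv$, two edges $e_1,e_2$ from $v$ to $w$, and an edge $wy$. Attach two $(-2)$-spheres as leaves to each of $x$ and $y$. All edges are positive. The torus $T=T_{xv}$ is separating and incompressible. Let $D_0$ be the decoration $(r_x,r_v,r_w,r_y)=(1,1,-1,1)$, so that $\xi_{D_0}$ is Stein fillable.

Consider the following eight decorations. Each has one curve, at the vertex marked $\bullet$.
\[
\begin{array}{c|c|c|c}
 & (r_x,r_v,r_w,r_y) & \text{curve parallel to the hole of} & \text{sign of that hole}\\ \hline
1 & (\bullet,1,-1,1) & xv & +\\
2 & (-1,\bullet,-1,1) & xv & -\\
3 & (-1,\bullet,1,1) & e_1\text{ or }e_2 & +\\
4 & (-1,-1,\bullet,1) & e_1\text{ or }e_2 & -\\
5 & (-1,1,\bullet,1) & wy & +\\
6 & (-1,1,-1,\bullet) & wy & -
\end{array}
\]
Slides relate rows 1 and 2, rows 3 and 4, and rows 5 and 6. Exchanges at $w$ relate the three decorations in rows 2 and 3. Exchanges at $v$ relate the three in rows 4 and 5. Any other exchange would take a label out of range. So these decorations form an equivalence class, and none is obstructed. The structure $\xi_1$ of row 1 is therefore tight.

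By (R3) and (R4), $\xi_1$ is obtained from $\xi_{D_0}$ by reversing the co-orientation on the side of $T$ containing $x$ and inserting a linear layer $Z$ of twisting $\pi$. Let $W_-\cup_TW_+$ be any $T^2\times I$ neighborhood of $T$ in $\xi_{D_0}$ with convex boundary. Then $\xi_1$ contains $\overline W_-\cup Z\cup W_+$, where the bar reverses the co-orientation. By Theorem \ref{layers} this is linear apart from outer layers. The same then holds for $W_-\cup W_+$, which is thus universally tight.

Now insert a layer of twisting $2\pi$ along $T$ in $\xi_{D_0}$. For one co-orientation of the layer, the result is overtwisted by (R3). For the other, we get row 1 with a second parallel curve at $x$. Move the curve nearer the hole as in rows 1 to 5. The remaining curve is then parallel to a hole of sign $-$, while $r_v=1$. This decoration is obstructed, so the result is overtwisted.
\end{proof}

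\section{Appendix}

Here we prove the facts about Farey paths and plumbings used in Section \ref{proofsec}. As before, $P$ is the shortest increasing Farey path from $s_0$ to $s_1$.

\begin{lem}\label{farey}
Let $N\ge2$, and let $\cS$ be the set of rationals with denominator less than $N$. Let $[s_0,s_1]\subset\mathbb R$ contain $J=[k/N,(k+1)/N]$, where $k\in\mathbb Z$. Then $\cS$ meets $J$. If $[s_0,s_1]$ contains two elements of $\cS$, or has one in its interior, then $\cS$ contains two vertices or a corner of $P$. If not, and $N\ge3$, then $s_0$ or $s_1$ has denominator less than $N/2$.
\end{lem}

\begin{proof}
If neither endpoint of $J$ lies in $\cS$, the endpoints are not Farey neighbors. So they are not consecutive in the Farey sequence of order $N$, and an element of $\cS$ lies between them.

A rational in $[s_0,s_1]$ that is not a vertex of $P$ lies between two consecutive vertices, both of smaller denominator. An interior vertex in $\cS$ whose neighbors are not in $\cS$ has smaller denominator than both, so it is a corner. This proves the second claim.

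In the remaining case, the only element of $\cS\cap[s_0,s_1]$ is an endpoint of both intervals, so its denominator $q$ is a proper divisor of $N$. Suppose $N=2q$, so that $q\ge2$. On the side of $J$, this element has a Farey neighbor with denominator $q'\in[2,q+1]$. That neighbor lies in $\cS$ and is at distance $1/(qq')\le1/N$, a contradiction.
\end{proof}

\begin{lem}\label{four}
If $s_0\in\{\infty,\pm2,\pm3,\dots\}$ and $s_1\in\{0,\pm\frac12,\pm\frac13,\dots\}$, then $\{-1,0,1,\infty\}$ contains two vertices or a corner of $P$.
\end{lem}

\begin{proof}
If $s_0\ge2$ or $s_0=\infty$, then $P$ contains $\infty$ and $\lfloor s_1\rfloor\in\{-1,0\}$. If $s_0\le-2$ and $s_1\ge0$, it contains $-1$ and $0$. Otherwise it contains $-2,-1,-\frac12$ consecutively, and $-1$ is a corner.
\end{proof}

\begin{lem}\label{topology}
Let $G$ be good, and let $\phi$ be a diffeomorphism of $Y$ isotopic to the identity.
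\begin{enumerate}
\item If $\phi$ fixes a link $L$ consisting of one fiber from each $M_v$, then $\phi(\bigsqcup T_e)$ is isotopic to $\bigsqcup T_e$ in $Y\setminus L$, respecting the labels.
\item If $\phi$ preserves each $M_v$, each $T_e$ and the classes $f_v$, then it preserves decorations.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $T_e$ are the JSJ tori of $Y\setminus L$, together with a boundary-parallel torus for each leaf of genus zero. So their union is unique up to isotopy. The induced automorphism of $G$ fixes the vertices and acts trivially on $H_1(G)$, which is a quotient of $H_1(Y)$. Hence it fixes the edges.

(2) The integers $r_v$ are sums of signs of slices, so they are preserved. We may take $\phi|_{M_v}$ to preserve the fibration, and we must show that the induced map of $\Sigma_v$ is isotopic to the identity. It preserves each hole, so this is automatic for a disk, an annulus or a pair of pants.

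Otherwise, let $\widehat M$ be the union of $M_v$ with the solid tori given by the arms at $v$. Their cores are singular fibers, since $G$ has no $(-1)$-spheres. Either $\widehat M=Y$, or $\widehat M$ is a piece of a decomposition of $Y$ along incompressible tori. In the latter case the nonabelian group $\pi_1(\widehat M)$ fixes only one vertex of the Bass--Serre tree, so it is its own normalizer. Thus $\phi$ acts by an inner automorphism on $\pi_1(\widehat M)$, and so on the fundamental group of the base orbifold. That group is infinite, so Baer's theorem for orbifolds \cite{ZVC} shows that the induced map is isotopic to the identity relative to the cone points.
\end{proof}

\end{document}
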